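\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\ZPP}{\mathsf{ZPP}}

\begin{document}
\title{Making the Grade: Spanners and the Approximability\\ of Buy-at-Bulk for Every Cost Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In uniform buy-at-bulk network design we route $k$ demands through a graph, and an edge with load $y$ costs $f(y)$ per unit length, where $f$ is concave. The best published bounds are an $O(\log k)$-approximation and a hardness of $\log^{1/4-\varepsilon}k$. Neither says which cost functions are the difficult ones. For arbitrary terminal pairs, no constant factor was known even for $f(y)=\sqrt y$.

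We show that the approximability is governed by an explicit quantity $\Psi_f(k)$. We give a deterministic $O(\Psi_f(k))$-approximation for every $f$. This is a constant-factor approximation for all power laws $y^\gamma$. We also prove a lower bound for every $f$, which matches up to a constant factor and a change in the argument of $\Psi_f$. Assuming $\NP\ne\ZPP$, a cost function admits a constant-factor approximation if and only if $\Psi_f$ is bounded. Intermediate thresholds occur: the best ratio is $\Theta(\log\log k)$ for $f(y)\approx y/\log y$, and $\Theta(\log^{a(1-a)}k)$ for $f(y)\approx y/\log^a y$ with $0<a<1$.

Both directions go through spanners. The algorithm uses \emph{graded} spanners, in which each further unit of stretch is spent in a geometrically lighter subgraph. The lower bound glues copies of a hard spanner instance together along the cosets of a finite matrix group.
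\end{abstract}

\section{Introduction}

Buy-at-bulk network design is the standard model of routing with economies of scale. The input is an undirected graph with edge lengths $d(e)$, together with $k$ unit demands, each a pair of vertices. We must choose a path for every demand. If $y_e$ paths use edge $e$, the cost is $\sum_e d(e)f(y_e)$ for a given concave function $f$. Tree embeddings give an $O(\log k)$-approximation for every $f$~\cite{AA97,FRT04}. Andrews~\cite{And04} showed that no $O(\log^{1/4-\varepsilon}n)$-approximation exists on $n$-vertex graphs, unless $\NP$ has quasi-polynomial Las Vegas algorithms.

Some cost functions are much easier than this. Constant factors are known for Steiner forest, where $f(y)=1$ for $y>0$~\cite{AKR95}, and for rent-or-buy, where $f(y)=\min\{y,M\}$~\cite{KGR02,GKPR07}. For other natural functions, including the power laws $y^\gamma$ that go back to Gilbert~\cite{Gil67}, we know of no constant-factor approximation in general graphs. When all demands share a sink the function hardly matters, since every $f$ admits a constant factor offline~\cite{GMM09,GP12} and a logarithmic one online~\cite{GRTU17}. With arbitrary pairs it does matter, and in this paper we determine how.

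Let $u(y)=f(y)/y$ be the cost per unit of flow at load $y$. For powers of two $x,\beta$ with $2\le\beta\le x\le k$, define
\[
\psi_f(x,\beta,k)=\frac1{u(x)}\min\Big\{u(x/\beta),\ \sum_{j\ge0:\ x\beta^j\le k}u(x\beta^j)\Big\},
\qquad \Psi_f(k)=\max_{x,\beta}\psi_f(x,\beta,k).
\]
To read this, imagine a good network whose edges carry load $x$, and two ways of doing without it. We can spread the flow over $\beta$ times as many edges, and pay the first term per unit. Or we can send the flow up a tree in which the load grows by a factor of $\beta$ at each step, and pay the second term. So $\Psi_f$ is large when, at some load, both alternatives are expensive.

\begin{theorem}[Algorithm]\label{thm:alg}
There is a deterministic polynomial-time $O(\Psi_f(k))$-approximation for uniform buy-at-bulk. The hidden constant does not depend on $f$.
\end{theorem}

\begin{corollary}[Power Laws]\label{cor:power}
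Uniform buy-at-bulk has an $O(1)$-approximation whenever $\log f(y)$ is a concave function of $\log y$. This includes $f(y)=y^\gamma$ for all $\gamma\in[0,1]$, with a constant independent of $\gamma$.
\end{corollary}

\paragraph{Lower Bounds.} Our second result shows that $\Psi_f$ is the right quantity for each individual function.

\begin{theorem}[Hardness]\label{thm:hard}
For every $\varepsilon\in(0,1)$ there is a $c>0$ such that the following hold for every efficiently computable cost function $f$, unless $\NP=\ZPP$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item No polynomial-time algorithm has ratio $c\,\Psi_f\big(2^{(\log k)^{1-\varepsilon}}\big)$ for all large $k$.
\item If $\Psi_f(k)\ge(\log k)^\varepsilon$ for all large $k$, then no polynomial-time algorithm has ratio $c\,\Psi_f(k^c)$ for all large $k$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Classification]\label{cor:class}
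Assume $\NP\neq\ZPP$. An efficiently computable cost function $f$ admits a constant-factor approximation if and only if $\Psi_f$ is bounded. Moreover, the best ratio achievable in polynomial time is
\begin{center}
\begin{tabular}{ll}
$\Theta(\log\log k)$ & for $f(y)=y/\ln(y+8)$,\\
$\Theta(\log^{a(1-a)}k)$ & for $f(y)=y/\ln^a(y+8)$, where $0<a<1$ is fixed,\\
$\Theta(\log k/\log\log k)$ & when $f$ is part of the input.
\end{tabular}
\end{center}
\end{corollary}

\paragraph{Spanners.} Gupta, Ravi, Talwar and Umboh~\cite{GRTU17} made the case that light spanners and light approximate shortest-path trees (LASTs) are the right building blocks for buy-at-bulk. We take that idea to the offline problem with arbitrary pairs, where we need two new facts about spanners. We write $|S|$ for the number of edges of a graph $S$.

\begin{theorem}[Graded Spanner]\label{thm:graded}
Let $T$ be a tree with $W$ edges in an unweighted graph $G$, and let $\beta\ge2$. In polynomial time we can find subgraphs $S_0,S_1,\dots$ of $G$ with $|S_j|=O(\beta^{1-j}W)$ and the following property. Any two vertices $a,b$ of $T$ are joined by a walk whose steps can be given grades so that, for every $j$, there are $O(d(a,b))$ steps of grade $j$ and they all lie in $S_j$.
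\end{theorem}

Forgetting the grades gives a spanner of lightness $O(\beta)$ and stretch $O(1+\log_\beta W)$. The next theorem says that such a trade-off is hard to beat, even when a far better subgraph exists.

\begin{theorem}[Spanner Gap]\label{thm:gap}
For every $\varepsilon\in(0,1)$ there are positive integers $a,\ell$ and a randomized reduction as follows. Its input is a 3SAT formula of sufficiently large size $N$ and integers $g\ge1$ and $2\le\beta\le2^{(\log N)^{1-\varepsilon}}$. In time $\poly(N,\beta^g)$ it either aborts or outputs an unweighted graph with $M\ge N$ vertex pairs. Every vertex has degree at most $\beta^a$ and lies in at most $\beta^a$ pairs.
\begin{enumerate}[label=(\alph*),noitemsep]
\item If the formula is satisfiable, every output has a subgraph with at most $M/\beta$ edges in which each pair is at distance at most $\ell$.
\item Otherwise, with probability at least $1/2$ the reduction does not abort, and every subgraph with at most $M/400$ edges leaves at least half of the pairs at distance more than $g$.
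\end{enumerate}
\end{theorem}

\subsection{Our Techniques}

\paragraph{From rent-or-buy to trees.} As in the single-sink algorithms of~\cite{GP12,GRTU17}, we solve one rent-or-buy instance per cable type and send each demand through layers of increasing type. With many sinks, a rent-or-buy path may visit many bought components, and the layers need not fit together. The clustering procedure of Bateni, Hajiaghayi and Marx~\cite{BHM11} lets us enlarge the layers so that each demand relies on just one component per layer, and so that these components are nested. This step loses only a constant factor, for every $f$.

\paragraph{Routing near a tree.} It remains to route pairs whose endpoints lie on a common tree. An ordinary spanner makes each pair pay its full stretch at one price per unit. In a graded spanner the edges of grade $j$ are few, so we can afford a large cable on them, and the $j$-th unit of stretch costs only $u(x\beta^{j-1})$. For a power law these prices form a geometric series. The grades come from Awerbuch's ball growing~\cite{Awe85}. The lightness comes from a potential argument in the spirit of~\cite{CW18,LS23}.

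\paragraph{Hardness.} We start from Andrews' idea~\cite{And04} of encoding labels by edges and using a random construction of high girth to force demands onto prescribed paths. Such a construction needs many connecting edges, which must be nearly free. Making them short weakens the girth argument. We keep them at unit length and instead share each one among many copies of the instance. The copies are arranged as the chambers of a right-angled building~\cite{Gre90,Dav98}, so that a detour through other copies can be retracted to the original copy. A representation of dimension twelve gives a finite version of small enough size.

\subsection{Other Related Work}

The approximation of buy-at-bulk was first studied by Salman et al.~\cite{SCRS97}. Mansour and Peleg~\cite{MP98} used light spanners for the case of a single cable type. Girth also drives the hardness of the basic spanner problem~\cite{DKR16}, where the stretch bound must be met exactly. In the non-uniform model each edge has its own cost function. There, Gholami and Hajiaghayi~\cite{GH26} recently improved the $O(\log^4k)$ ratio of~\cite{CHKS10} to $O(\log^2k/(\log\log k)^2)$ and proved an $\Omega(\log k/\log\log k)$ integrality gap. For the online problem see~\cite{GRTU17,BFU20}. All results in this paper concern the offline problem.

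\section{Preliminaries}\label{sec:prelim}

Edge lengths are positive, and the two ends of each demand are distinct and connected. Demands may repeat, and $k\ge2$. We write $d(a,b)$ for distance in $G$, $d_H(a,b)$ for distance in a graph $H$, and $d(H)$ for total length. A difference of subgraphs means the difference of their edge sets. Logarithms are binary.

The cost function is concave and non-decreasing with $f(0)=0<f(1)$, and it may jump at $0$. Hence $f$ is subadditive, $u$ is non-increasing, and $u(y/\beta)\le\beta u(y)$ for $\beta\ge1$. We may route along walks, since shortening a walk to a path only lowers loads. For all $y\ge0$ and $z>0$ we have $f(y)\le f(z)+u(z)y$. So walks of total length $R$ inside a subgraph $S$ cost at most
\begin{equation}\label{eq:cable}
f(z)\,d(S)+u(z)\,R .
\end{equation}

\subsection{Evaluating $\Psi_f$}\label{sec:examples}

The function $\Psi_f$ is non-decreasing and at least $1$. Also
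\begin{equation}\label{eq:psibound}
\psi_f(x,\beta,k)\le\min\{\beta,\,1+\log_\beta k\}=O(\log k/\log\log k).
\end{equation}

Suppose $\log f(y)$ is concave in $\log y$, and put $\theta=u(x)/u(x/\beta)\le1$. Then $u(x\beta^j)\le\theta^ju(x)$, so $\psi_f\le\min\{1/\theta,1/(1-\theta)\}\le2$. Thus Corollary~\ref{cor:power} follows from Theorem~\ref{thm:alg}.

Next let $f(y)=y/\ln^a(y+8)$ with $0<a\le1$, and put $X=\log x$ and $L=\log k$. If $\beta\le\sqrt x$, the first term of $\psi_f$ is $O(1)$. Otherwise it is $O(X^a)$, and it is $\Theta(X^a)$ for $\beta=x$. In this range the second term is $\Theta(\sum_{1\le j\le L/X}j^{-a})$. For $a<1$ this is $\Theta((L/X)^{1-a})$, and balancing at $X\approx L^{1-a}$ gives $\Psi_f=\Theta(L^{a(1-a)})$. For $a=1$ it is $\Theta(1+\log(L/X))$, and $X\approx\log L$ gives $\Psi_f=\Theta(\log L)$.

Finally, take the single cable $f(y)=x+y$ for $y>0$, with $x=\beta=\Theta(\log k)$. Both terms are then $\Omega(\log k/\log\log k)$, so~\eqref{eq:psibound} is tight.

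\subsection{Decomposition into rent-or-buy instances}\label{sec:decomp}

In this subsection and in \S\ref{sec:alg} we replace $f(y)$ by $f(\min\{y,k\})$. This changes neither $\Psi_f(k)$ nor the cost of a solution.

Let $x_0=1$. Given $x_i$, let $x_{i+1}$ be the least power of two $y>x_i$ with $f(y)\ge6f(x_i)$ and $u(y)\le u(x_i)/2$. Let $x_I$ be the last one that exists. Put $\sigma_i=f(x_i)$ and $u_i=u(x_i)$ for $i\le I$, and put $\sigma_{I+1}=6\sigma_I$ and $u_{I+1}=0$. Since $u(y)\to0$, we have $f(k)<\sigma_{I+1}$.

Let $\OPT$ be the optimal cost, and let $\OPT_0$ be $\sigma_0$ times the length of an optimal Steiner forest. For $1\le i\le I+1$, let $\OPT_i$ be the optimum for the rent-or-buy function $\min\{\sigma_i,u_{i-1}y\}$. The following is a version of a standard decomposition; compare~\cite[\S2.2]{GRTU17}.

\begin{lemma}\label{lem:decomp}
$\sum_{i=0}^{I+1}\OPT_i\le16\OPT$.
\end{lemma}
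\begin{proof}
It suffices to show $\sigma_0+\sum_{i\ge1}\min\{\sigma_i,u_{i-1}y\}\le16f(y)$ for $y\ge1$, and apply this to each edge of an optimal routing. Let $j\le I$ be largest with $x_j\le y$. The terms with $i\le j$ sum to at most $2\sigma_j\le2f(y)$. Those with $i\ge j+2$ sum to at most $2u_{j+1}y\le2f(y)$.

Consider the term $j+1$. If $j=I$, it is at most $6f(y)$. Otherwise $y'=x_{j+1}/2$ fails one of the two conditions defining $x_{j+1}$. If $f(y')<6\sigma_j$, then $\sigma_{j+1}\le2f(y')\le12f(y)$. If $u(y')>u_j/2$, then $u(y)\ge u_{j+1}\ge u_j/4$, so $u_jy\le4f(y)$.
\end{proof}

\section{Graded Spanners}\label{sec:graded}

In this section we prove Theorem~\ref{thm:graded}.

\paragraph{High-level overview.} Ball growing produces a graded spanner for a single distance scale. Applying it to all of $T$ at every scale would lose a logarithmic factor. We therefore apply it only where the tree ends, branches, or passes close to itself. At each such place the tree can be shortened before we move to the next scale, and this saving pays for the spanner edges.

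\subsection{Finding the folds}

We grow an auxiliary graph $H$, starting from $T$. To \emph{attach} two of its vertices $p,q$ is to join them by a new path with $\max\{1,d(p,q)\}$ edges, laid along a shortest path of $G$. So each vertex of $H$ has a position in $G$, and $d(p,q)$ means the distance between positions. Walks in $H$ map to walks in $G$ that are no longer. The \emph{scales} are $r=1,8,8^2,\dots$, up to the first one that is at least $W$.

\begin{lemma}\label{lem:folds}
In polynomial time we can build $H$ with $|H|\le2W$, and vertex sets $A_r$ with $\sum_r r|A_r|\le2W$, such that the following holds. If $a,b$ are vertices of $T$ with $d(a,b)\le r$, then either $d_H(a,b)\le34r$, or both $a$ and $b$ are within $H$-distance $62r$ of $A_r$.
\end{lemma}
\begin{proof}
We maintain a tree $T_r\subseteq H$ such that every vertex of $T$ is within $H$-distance $r$ of $T_r$. Initially $T_1=T$. At scale $r$ we construct $A_r$ and $T_{8r}$ so that both $r|A_r|/2$ and the number of new edges are at most $|T_r|-|T_{8r}|$. The two size bounds then follow by telescoping.

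If $T_r$ has diameter at most $2r$, take $A_r=\emptyset$ and $T_{8r}=T_r$; all pairs have $d_H(a,b)\le4r$. Otherwise delete all leaves of $T_r$, and do this $r$ times in all. The resulting tree $U$ has $\lambda\ge2$ leaves. The number of leaves never increases in this process, so $|T_r|-|U|\ge r\lambda$. Every vertex of $T$ is within $H$-distance $2r$ of $U$. Let $S$ be the set of vertices of $U$ whose degree is not two, so $|S|\le2\lambda$.

Call a vertex $p$ of $U$ \emph{folded} if $d_U(p,S)>30r$ and $p$ has a \emph{partner} $q(p)$ in $U$ with
\[
d(p,q(p))\le5r\qquad\text{and}\qquad d_U(p,q(p))>30r.
\]
Let $A'$ be a maximal set of folded vertices at pairwise $U$-distance more than $60r$, and set $A_r=S\cup A'$.

Suppose $d(a,b)\le r$, and choose $a',b'$ in $U$ within $H$-distance $2r$ of $a,b$. Then $d(a',b')\le5r$. If $d_U(a',b')\le30r$, then $d_H(a,b)\le34r$. If not, each of $a',b'$ is within $30r$ of $S$ or is folded, so it is within $U$-distance $60r$ of $A_r$. This proves the distance property.

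It remains to construct $T_{8r}$. For $p\in A'$, the ball $I_p$ of radius $30r$ around $p$ in $U$ is a path of degree-two vertices. These paths are disjoint, and $q(p)\notin I_p$. Call $p$ \emph{good} if $I_p$ contains at most two of the $|A'|$ partners. At least $2|A'|/3$ vertices are good. For good $p$, each half of $I_p$ contains a subpath of $10r$ edges with no partner in its interior. Choose one such \emph{segment} on each side of $p$.

Removing the interiors of all segments cuts $U$ into pieces. Contracting the pieces gives a tree whose edges are the segments. The piece containing a good $p$ lies inside $I_p$, so it contains neither $q(p)$ nor another good vertex. Hence the pairs $(p,q(p))$, for good $p$, are non-loop edges that touch at least $2|A'|/3$ pieces. They contain a forest $J$ with $|J|\ge|A'|/3$.

Extend $J$ to a spanning tree on the pieces by adding segments. Exactly $|J|$ segments are left out. Form $T_{8r}$ from $U$ by attaching the pairs of $J$ and deleting the interiors of those $|J|$ segments. We have added at most $5r|J|$ edges and deleted $10r|J|$, so
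\[
|T_r|-|T_{8r}|\ge r\lambda+5r|J|.
\]
This bounds both the number of new edges and $r|A_r|/2$. Finally, every vertex of $U$ is within $H$-distance $5r$ of $T_{8r}$, which restores the invariant.
\end{proof}

\subsection{Assigning the grades}

\begin{proof}[Proof of Theorem~\ref{thm:graded}]
For each scale $r$, form a graph on $A_r$ in which $p,q$ are adjacent when $d(p,q)\le125r$. Repeat the following until this graph is empty. Pick a vertex, let $B_i$ be the ball of radius $i$ around it in the remaining graph, and let $h\ge0$ be least with $|B_{h+1}|\le\beta|B_h|$. Take a breadth-first tree of $B_{h+1}$, and give grade $h+1-i$ to the edge from each vertex of depth $i$ to its parent. Then delete $B_h$.

By the choice of $h$, this tree has at most $|B_{h+1-j}|\le\beta^{1-j}|B_h|$ edges of grade $j$. The deleted balls are disjoint, so scale $r$ creates at most $\beta^{1-j}|A_r|$ edges of grade $j$. Let $S_j$ be the union, over all scales, of shortest paths in $G$ between the ends of these edges. Add the image of $H$ to $S_0$. Lemma~\ref{lem:folds} gives $|S_j|=O(\beta^{1-j}W)$.

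Given distinct $a,b$, take the scale with $d(a,b)\le r<8d(a,b)$. If $d_H(a,b)\le34r$, walk in $H$. Otherwise walk in $H$ from $a$ and $b$ to vertices $p,q\in A_r$, using at most $62r$ steps each. Then $d(p,q)\le125r$. When the first of $p,q$ was deleted, both were in the current ball $B_{h+1}$. The path between them in its tree has at most two edges of each grade. So our walk has $O(r)$ steps of each grade.
\end{proof}

\section{The Buy-at-Bulk Algorithm}\label{sec:alg}

We now prove Theorem~\ref{thm:alg}. Write $\Psi=\Psi_f(k)$. We first handle pairs that lie on a given tree, and then reduce the general problem to this case.

\subsection{Routing near a tree}

\begin{lemma}\label{lem:route}
Let $x\ge1$ be a power of two and let $T$ be a tree in $G$ of length $W$. Take any list of pairs of vertices of $T$ whose distances in $G$ sum to $R$. In polynomial time we can route these pairs at cost $O(\Psi)\,(f(x)W+u(x)R)$.
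\end{lemma}
\begin{proof}
If $x\ge k$, route along $T$ at cost at most $f(k)W=f(x)W$. If $u(1)\le\Psi u(x)$, route along shortest paths at cost at most $u(1)R$. Otherwise let $\beta$ be the least power of two with $u(x/\beta)>\Psi u(x)$, so that $2\le\beta\le x$. By minimality, $u(x/\beta)\le2\Psi u(x)$. By the definition of $\Psi$, the terms $u(x\beta^j)$ with $x\beta^j\le k$ sum to at most $\Psi u(x)$. The later terms decrease geometrically, because $f$ is constant beyond $k$. Hence
\begin{equation}\label{eq:sum}
\sum_{j\ge0}u(x\beta^{j-1})=O(\Psi)\,u(x).
\end{equation}

Next we make the graph unweighted. Let $n$ be its number of vertices. Route the pairs at distance at most $W/n^2$ along fixed shortest paths. These paths have a union of length at most $W$, so~\eqref{eq:cable} bounds their cost by $f(x)W+u(x)R$. For the other pairs, delete edges longer than $W$, round lengths up to multiples of $W/n^3$, and subdivide into edges of that length. This at most doubles $W$ and the distances of these pairs. A routing along paths in the new graph is a routing in $G$ of no greater cost.

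Route along the walks of Theorem~\ref{thm:graded}. By~\eqref{eq:cable} with $z=x\beta^{j-1}$, the steps of grade $j$ cost at most
\[
f(z)\cdot O(\beta^{1-j}W)+u(z)\cdot O(R)=O\big(u(x\beta^{j-1})\,(xW+R)\big).
\]
Now sum over $j$, using subadditivity and~\eqref{eq:sum}.
\end{proof}

\subsection{Layers and waypoints}

We use the following guarantee of prize-collecting clustering.

\begin{lemma}[{\cite[\S3]{BHM11}}]\label{lem:pc}
Given a graph with edge lengths and vertex potentials $\phi_v\ge0$, one can find in polynomial time a subgraph $Z$ with $d(Z)\le2\sum_v\phi_v$ and the following property. For every connected subgraph $L$, all vertices of $L$, apart from a set of total potential at most $d(L)$, lie in one component of $Z$.
\end{lemma}

Here and below, isolated vertices count as components.

\begin{corollary}\label{cor:core}
Given a subgraph $H$ of $G$, one can find in polynomial time a subgraph $F\supseteq H$ with $d(F)\le3d(H)$ such that, for every connected subgraph $L$ of $G$, some component $K$ of $F$ has $d(L\setminus K)\le2d(L\setminus H)$.
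\end{corollary}
\begin{proof}
Contract each component of $H$ to a vertex whose potential is its length. Apply Lemma~\ref{lem:pc} and let $F=H\cup Z$. After contraction $L$ has length at most $d(L\setminus H)$. So the components of $H$ that meet $L$ all lie in one component $K$ of $F$, apart from some of total length at most $d(L\setminus H)$. An edge of $L\setminus K$ is either in one of these or outside $H$.
\end{proof}

The algorithm has four steps, using the levels of \S\ref{sec:decomp}.

\paragraph{1. Rent-or-buy.} Let $H_0$ be a $2$-approximate Steiner forest~\cite{AKR95}. For $1\le i\le I+1$, let $H_i$ be the edges bought by an $O(1)$-approximate solution to the $i$-th rent-or-buy instance~\cite{KGR02}. For a demand $(s,t)$, let $P_i$ be an $s$--$t$ path minimizing the rent $\rho_i=d(P_i\setminus H_i)$. Thus $\rho_0=0$. Put $\rho_{I+2}=d(s,t)$.

\paragraph{2. Layers.} Let $F_{I+2}=\emptyset$. For $i=I+1,\dots,0$, obtain $F_i$ by applying Corollary~\ref{cor:core} to $H_i\cup F_{i+1}$.

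\paragraph{3. Waypoints.} For each demand let $j\le I+1$ be least with $d(s,t)\le4(\rho_j+\rho_{j+1})$. For $i\le j$, let $K_i$ be a component of $F_i$ with $d(P_i\setminus K_i)\le2\rho_i$. By the choice of $j$ we have $2\rho_i<d(s,t)$, so $P_i$ meets $K_i$. Let $a_i$ and $b_i$ be the first and last vertices of $P_i$ in $K_i$. Then
\begin{equation}\label{eq:way}
d(s,a_i)+d(b_i,t)\le2\rho_i,
\end{equation}
and in particular $a_0=s$ and $b_0=t$. The demand will travel through $a_0,\dots,a_j,b_j,\dots,b_0$. It creates the \emph{level-$i$ pairs} $(a_i,a_{i+1})$ and $(b_{i+1},b_i)$ for each $i<j$, and the level-$j$ pair $(a_j,b_j)$.

\paragraph{4. Routing.} For $i\le I$, route the level-$i$ pairs by applying Lemma~\ref{lem:route}, with $x=x_i$, to a spanning tree of each component of $F_i$. Route the level-$(I+1)$ pairs inside $F_{I+1}$. Concatenate the resulting walks for each demand.

\subsection{Analysis}

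Step 4 needs the ends of each level-$i$ pair to be in one component of $F_i$. This follows from the next lemma.

\begin{lemma}
For every demand and every $i<j$, we have $K_{i+1}\subseteq K_i$.
\end{lemma}
\begin{proof}
Let $L=P_i\cup P_{i+1}$. Since $H_{i+1}\subseteq F_{i+1}$, its length outside $H_i\cup F_{i+1}$ is at most $\rho_i+\rho_{i+1}$. So some component $K$ of $F_i$ has $d(L\setminus K)\le2(\rho_i+\rho_{i+1})$. The edges of $P_i$ outside $K\cap K_i$ then have length at most $4(\rho_i+\rho_{i+1})<d(s,t)$. Hence $K$ meets $K_i$. In the same way, using $P_{i+1}$, it meets $K_{i+1}$. As $F_{i+1}\subseteq F_i$, we get $K_{i+1}\subseteq K=K_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $R_i$ be the sum of the distances of all level-$i$ pairs. By Lemma~\ref{lem:route}, subadditivity, and $f(k)\le\sigma_{I+1}$, the routing costs at most
\[
O(\Psi)\sum_{i=0}^{I+1}\big(\sigma_id(F_i)+u_iR_i\big).
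\]
We have $\sigma_id(F_i)\le3\sigma_id(H_i)+\frac12\sigma_{i+1}d(F_{i+1})$ for $i\le I$, and $d(F_{I+1})\le3d(H_{I+1})$. So $\sum_i\sigma_id(F_i)\le6\sum_i\sigma_id(H_i)$. By~\eqref{eq:way} and the choice of $j$, each demand contributes at most $6(\rho_i+\rho_{i+1})$ to $R_i$. Since $\rho_0=0$, $u_{I+1}=0$ and $u_i\le u_{i-1}$,
\[
\sum_iu_iR_i\le12\sum_{i=1}^{I+1}u_{i-1}\sum_{\text{demands}}\rho_i .
\]
Together these are at most a constant times the total cost of the solutions from Step~1. That total is $O(\OPT)$ by Lemma~\ref{lem:decomp}.
\end{proof}

\paragraph{Two extensions.} The algorithm evaluates $f$ at only $O(\log k)$ loads and treats identical demands identically. With the randomized rent-or-buy algorithm of~\cite{GKPR07}, it therefore also handles integer demands written in binary, with $k$ equal to their sum.

Also, the factor $\Psi$ enters only through Lemma~\ref{lem:route}. In a planar graph, Klein's subset spanner~\cite{Kle06} is a subgraph of length $O(W)$ that preserves all distances between vertices of $T$ up to a factor of $2$. Routing in it and applying~\eqref{eq:cable} removes the factor $\Psi$. Hence \emph{in planar graphs, every concave $f$ admits an $O(1)$-approximation.}

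\section{Hardness of Sparse Spanners}\label{sec:gap}

In this section we prove Theorem~\ref{thm:gap}. Hidden constants depend only on $\varepsilon$. We use low-error PCPs in the following form; see also~\cite[\S1]{DHK15}.

\begin{theorem}[\cite{RS97,AS03,DFKRS11}]\label{thm:pcp}
For every $\varepsilon'>0$ there is a constant $q$ such that, for $2^{-(\log N)^{1-\varepsilon'}}\le\delta\le1/2$, a 3SAT formula of size $N$ reduces in polynomial time to a system of $q$-ary constraints over an alphabet of size $\poly(1/\delta)$. If the formula is satisfiable, some labeling satisfies all constraints. Otherwise every labeling satisfies at most a $\delta$ fraction of them.
\end{theorem}

Take $\varepsilon'=\varepsilon/2$ and $\delta=(40\beta^2)^{-q}/20$. The alphabet then has size $R=\beta^{O(1)}$. Let $m$ be the number of constraints, and let $\deg(v)\ge1$ be the number that contain variable $v$. We may assume that each constraint is satisfiable and has exactly $q$ distinct variables.

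\paragraph{High-level overview.} We first build an instance $G_0$ in which only some edges have to be paid for. The main difficulty is that a path can bypass an unbought edge through the gadget of another pair. We control this by closing the bought set under such bypasses and showing that it stays small. We then remove the need for free edges by sharing them among copies of $G_0$.

\subsection{An instance with free edges}

Let $D=100q\beta$, and let $h$ be the least integer with $\beta^{h-5}\ge41DR^q$. Note that $h=O(1)$. Put
\[
\Lambda=qhR^q,\qquad Z=40NqmR\,(D\Lambda^2)^g,\qquad B=Zqm .
\]
For each variable $v$ and label $\alpha$, create a \emph{pool} of $Z\deg(v)$ \emph{paid} edges. All paid edges are vertex-disjoint.

For each constraint create $DZ$ \emph{requests}, which makes $100\beta B$ in all. A request $\tau$ has its own terminals $s_\tau,t_\tau$ and one \emph{route} for each satisfying assignment of its constraint. The route makes $h$ \emph{picks} from each of the $q$ pools named by that assignment. The $h$ picks from one pool form a \emph{block}. Each pick selects a uniformly random edge of its pool, independently of all others. We string the $qh$ selected edges together, from $s_\tau$ to $t_\tau$, with $qh+1$ new \emph{free} edges that are \emph{owned} by $\tau$.

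A request makes at most $\Lambda$ picks. A pool of size $\nu$ has at most $\nu DR^q$ blocks, and hence at most $\nu D\Lambda$ picks.

The \emph{incidence graph} is the bipartite multigraph with one edge for each pick, joining the request to the selected paid edge. Delete every request that lies on a cycle of length at most $2g$ in it, counting parallel edges as a cycle. Also delete every request that has a pick whose edge is selected by more than $20D\Lambda^2$ other picks. Abort if more than half of the requests are deleted.

Let $G_0$ consist of the paid edges and the routes of the surviving requests. Its maximum degree is $\beta^{O(1)}$, and its number $\Phi$ of free edges is between $B$ and $\beta^{O(1)}B$. The routes of a surviving request $\tau$ are internally disjoint paths; call their union $\Theta_\tau$.

\begin{lemma}\label{lem:random}
With probability at least $1/2$, we do not abort and the following holds.
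\begin{itemize}
\item[$(*)$] In each pool, of size $\nu$ say, every set $S$ with $1\le|S|\le\nu/\beta$ contains fewer than $|S|/2$ blocks.
\end{itemize}
\end{lemma}
\begin{proof}
We count the cycles of length $2j$ through a fixed request by following their picks. There are at most $\Lambda^2$ choices for the two picks of the first request. Each further request contributes an expected factor of at most $D\Lambda$ for a pick that agrees with the previous one, and a factor of at most $\Lambda$ for its second pick. The cycle closes with probability at most $1/Z$. So the request lies on a short cycle with probability at most $\sum_{j\le g}(D\Lambda^2)^j/Z\le1/20$.

Each pick agrees with at most $D\Lambda$ others in expectation, so the second deletion rule applies with probability at most $1/20$. By Markov's inequality we abort with probability at most $1/5$.

For $(*)$, fix a pool and a size $s$, and put $\eta=s/\nu\le1/\beta$. Each block lies in a given set of size $s$ with probability $\eta^h$, independently. By the Chernoff bound and a union bound, some such set contains at least $s/2$ blocks with probability at most
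\[
(e/\eta)^s\big(2eDR^q\eta^{h-1}\big)^{s/2}=\big(2e^3DR^q\eta^{h-3}\big)^{s/2}\le\eta^s\le s2^{1-s}/\nu .
\]
The sum over $s$ is at most $4/Z$. There are at most $qmR$ pools, so $(*)$ fails with probability at most $1/10$.
\end{proof}

From now on, requests, routes and blocks are those that survive. A set $H$ of paid edges \emph{serves} $\tau$ if $s_\tau$ and $t_\tau$ are joined by a path of at most $g$ edges, each free or in $H$. Call $H$ \emph{closed} if no route has exactly one paid edge outside $H$.

\begin{lemma}\label{lem:closed}
If a closed set $H$ serves $\tau$, then it contains all paid edges of some route of $\tau$.
\end{lemma}
\begin{proof}
Take a shortest $s_\tau$--$t_\tau$ path $P$ among free edges and edges of $H$. Group its consecutive free edges by owner, and let the owners be $\tau=\tau_0,\tau_1,\dots,\tau_r=\tau$, where $r\le g$. The path passes from $\tau_{i-1}$ to $\tau_i\ne\tau_{i-1}$ at an endpoint of, or across, a paid edge $e_i$ that both requests picked. If $r=0$, then $P$ lies in $\Theta_\tau$ and is a route, as required.

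Suppose $r\ge1$. Then $\tau_0e_1\tau_1\cdots e_r\tau_r$ is a closed walk of length at most $2g$ in the incidence graph. It contains no cycle, so it backtracks: $e_i=e_{i+1}=e$ for some $0<i<r$. The part of $P$ from the first to the last free edge of the $i$-th group is then a path in $\Theta_{\tau_i}-e$ between the two ends of $e$. Any such path contains all other edges of the route of $\tau_i$ through $e$. Since $H$ is closed, $e\in H$. Replacing this part by $e$ shortens $P$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:base}
If the formula is satisfiable, some set of $B$ paid edges contains all paid edges of one route of every request. If it is unsatisfiable, $(*)$ holds, and we did not abort, then any set $H$ of at most $\beta B$ paid edges serves at most a quarter of the requests.
\end{lemma}
\begin{proof}
For the first part, take the pools named by a satisfying labeling.

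For the second, call a pool \emph{heavy} if $H$ contains more than a $1/(2\beta)$ fraction of it, and \emph{light} otherwise. Enlarge $H$ to $H'$ as follows. Add all edges of every heavy pool. In a light pool, start with the set $S_0$ of its edges in $H$. While some block has exactly one edge outside the current set, add that edge.

If $S_0$ is empty, nothing is added. Otherwise each addition completes a new block, so reaching size $2|S_0|$ would contradict $(*)$. The final set is therefore smaller than $2|S_0|$, and by $(*)$ it contains at most $|S_0|$ blocks. Thus $H'$ is closed and contains at most $\beta B$ blocks of light pools.

Call a constraint \emph{covered} if one of its satisfying assignments names only heavy pools. By Lemma~\ref{lem:closed}, a served request either belongs to a covered constraint or has one of those $\beta B$ blocks.

Let $L_v$ be the number of heavy pools of variable $v$. From $|H|\le\beta Zqm$ we get $\sum_v\deg(v)L_v\le2\beta^2qm$. So all but a $1/20$ fraction of the constraints have $\sum L_v\le40\beta^2q$, summing over their variables, and hence $\prod L_v\le(40\beta^2)^q$. Label each variable by a uniformly random heavy pool, if it has one. A covered constraint of this kind is then satisfied with probability at least $(40\beta^2)^{-q}$. By the choice of $\delta$, at most a $1/20+1/20$ fraction of all constraints are covered. So at most $10\beta B+\beta B$ requests are served, out of at least $50\beta B$.
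\end{proof}

\subsection{A group for sharing the free edges}

Subdivide each free edge of $G_0$ once to obtain $G_1$. Call the vertices of $G_1$ \emph{letters}, and call the halves of free edges \emph{links}. Each link joins an \emph{old} letter, which is a vertex of $G_0$, to a \emph{new} one. Two letters \emph{conflict} if they are distinct and not linked. Let $Q$ be the power of two in $[4\Phi/B,8\Phi/B)$, so $Q=\beta^{O(1)}$. Let $\mathcal Q$ be the additive group $\F_2^{\log Q}$.

A \emph{word} is a sequence of \emph{syllables} $(p,t)$, where $p$ is a letter and $0\neq t\in\mathcal Q$. It is \emph{reduced} if any two syllables with the same letter are separated by a syllable whose letter conflicts with theirs. We \emph{append} $(p,t)$ to a reduced word as follows.
\begin{itemize}[noitemsep]
\item If $t=0$, do nothing.
\item Otherwise, if some syllable $(p,t')$ is followed only by letters linked to $p$, replace it by $(p,t'+t)$, or delete it if $t'+t=0$.
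\item Otherwise, put $(p,t)$ at the end.
\end{itemize}
The result is reduced. Indeed, a deleted syllable conflicts with nothing after it, so it separated no pair. In the third case, the last earlier syllable with letter $p$, if any, is followed by a conflicting one.

A word is \emph{short} if it arises from the empty word by appending $(p_0,t_0),\dots,(p_r,t_r)$, where $p_0,\dots,p_r$ is a walk in $G_1$ and $r\le g$. There are $\poly(N,\beta^g)$ short words.

\begin{lemma}\label{lem:group}
In time $\poly(N,\beta^g)$ we can list a finite group $\Gamma$ and, for each letter $p$, an injective homomorphism $t\mapsto X(p,t)$ from $\mathcal Q$ to $\Gamma$, such that:
\begin{enumerate}[label=(\roman*),noitemsep]
\item $X(p,t)$ and $X(p',t')$ commute whenever $p$ and $p'$ are linked;
\item for every nonempty short word, the product of its syllables is not the identity.
\end{enumerate}
\end{lemma}
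\begin{proof}
Let $\F$ be a sufficiently large field of characteristic two and size $\poly(N,\beta^g)$. Identify $\mathcal Q$ with an additive subgroup of $\F$, and give the letters distinct elements $\xi_p\in\F$. Put $b_p(Y)=(Y-\xi_v)(Y-\xi_w)$ if $p$ subdivides the edge $vw$, and $b_p(Y)=1$ if $p$ is old. Define row and column vectors of dimension $12$ by
\[
\varphi_p=\operatorname{coef}_4\big((\xi_p-Y)b_p\big)\otimes(1,\xi_p,\xi_p^2),\qquad
\mathbf v_p=\big((1,\xi_p,\xi_p^2,\xi_p^3)\otimes\operatorname{coef}_3(b_p)\big)^{\!\top},
\]
where $\operatorname{coef}_i$ lists the coefficients of $1,Y,\dots,Y^{i-1}$. These vectors are nonzero. Moreover
\[
\varphi_p\mathbf v_{p'}=(\xi_p-\xi_{p'})\,b_p(\xi_{p'})\,b_{p'}(\xi_p),
\]
which is nonzero exactly when $p$ and $p'$ conflict. Give old letters weight $\omega(p)=g+3$ and new letters weight $g+2$. With an indeterminate $z$, set
\[
X(p,t)=I+t\,z^{\omega(p)}\,\mathbf v_p\varphi_p .
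\]
This is a homomorphism in $t$, and (i) holds.

Consider a nonempty short word. A \emph{chain} is a nonempty subsequence of it in which consecutive letters conflict. The product of the word, minus $I$, expands into one term for each chain. That term is a nonzero constant matrix times $z$ raised to the total weight of the chain. We claim that the chain of largest weight is unique.

The word has at most $g+1$ syllables, so a chain of largest weight is a longest chain. Define the \emph{depth} of a syllable as the length of the longest chain ending at it. Of two conflicting syllables, the later one is deeper. Of two with the same letter, the later one is deeper by at least two, since the word is reduced. This has two consequences. Distinct syllables of equal depth are linked, so one is old and one is new. Old syllables of depths $i$ and $i+1$ conflict and occur in that order.

The $i$-th syllable of a longest chain has depth $i$. Given two different longest chains, form a sequence by taking the old syllable at each depth where they differ, and the common syllable elsewhere. Two consecutive entries either belong to one of the two chains or are both old. So the sequence is a chain. It is at least as heavy as both chains and strictly heavier than one of them. This proves the claim.

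Hence, for each nonempty short word, some entry of the product minus $I$ is a nonzero polynomial of degree at most $(g+1)(g+3)$. Since $\F$ is large, exhaustive search finds a nonzero value of $z$ that is a root of none of these polynomials. Substitute it and take $\Gamma=\mathrm{GL}_{12}(\F)$.
\end{proof}

\subsection{Gluing the copies}

Let $A_p=\{X(p,t):t\in\mathcal Q\}$. If $pp'$ is a link, then $A_pA_{p'}$ is a subgroup of $\Gamma$. The output graph $G$ has
\begin{itemize}[noitemsep]
\item a node $[p,cA_p]$ for every letter $p$ and every left coset $cA_p$;
\item a \emph{junction} $[pp',cA_pA_{p'}]$ for every link $pp'$ and every left coset of $A_pA_{p'}$;
\item a \emph{shared} edge from $[p,cA_p]$ to $[pp',cA_pA_{p'}]$, for every link $pp'$ at $p$ and every coset $cA_p$;
\item an edge $e_c$ from $[v,cA_v]$ to $[w,cA_w]$, for every paid edge $e=vw$ and every $c\in\Gamma$.
\end{itemize}
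So each $c\in\Gamma$ gives a copy of $G_0$ in which free edges are paths of four shared edges. For each request $\tau$ and each $c$, we output the pair $(\tau,c)$ consisting of $[s_\tau,cA_{s_\tau}]$ and $[t_\tau,cA_{t_\tau}]$. The number $M$ of pairs lies between $50\beta B|\Gamma|$ and $100\beta B|\Gamma|$. Degrees, and the number of pairs at any node, are $\beta^{O(1)}$.

For a subgraph $H$ of $G$, let $H_c=\{e:e_c\in H\}$. The next lemma shows that other copies are of no use to a short path.

\begin{lemma}[Retraction]\label{lem:retract}
If the pair $(\tau,c)$ is at distance at most $g$ in $H$, then $H_c$ serves $\tau$.
\end{lemma}
\begin{proof}
We first convert the path into a walk $s_\tau=p_0,\dots,p_r=t_\tau$ in $G_1$ with $r\le g$, and elements $c=c_0,c_1,\dots,c_{r+1}=c$ with $c_{i+1}\in c_iA_{p_i}$. Each step $p_{i-1}p_i$ will be a link or a paid edge in $H_{c_i}$.

Follow the path, keeping the current node equal to $[p_i,c_iA_{p_i}]$. If the next edge is $e_{c'}$, step along $e$ and put $c_{i+1}=c'$. Otherwise the next two edges pass through the junction of a link $p_ip'$. Since $A_{p_i}$ and $A_{p'}$ commute, they lead either to $[p',c_i\gamma A_{p'}]$ with $\gamma\in A_{p_i}$, or to $[p_i,c_i\gamma'A_{p_i}]$ with $\gamma'\in A_{p'}$. In the first case step to $p'$, with $c_{i+1}=c_i\gamma$. In the second step to $p'$ and back, with $c_{i+1}=c_i$ and $c_{i+2}=c_i\gamma'$. At the end of the path we have $c\in c_rA_{p_r}$, as needed.

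Write $c_{i+1}=c_iX(p_i,t_i)$, and let $w_i$ be the word obtained by appending $(p_0,t_0),\dots,(p_i,t_i)$. By Lemma~\ref{lem:group}(i), its product is $c^{-1}c_{i+1}$. By (ii), $w_r$ is empty. Define the \emph{shadow} $y_i$ to be the first letter of $w_i$, or $p_i$ if $w_i$ is empty. Then $y_0=s_\tau$ and $y_r=t_\tau$.

If $w_{i-1}$ is empty, then $c_i=c$ and $(y_{i-1},y_i)=(p_{i-1},p_i)$. So the shadow moves along a link or an edge of $H_c$. If $w_{i-1}$ is not empty, the shadow can change only when the first syllable is deleted, and then $y_{i-1}=p_i$. Either the word becomes empty and $y_i=p_i$, or its new first letter is linked to $p_i$. Thus the shadow goes from $s_\tau$ to $t_\tau$ in at most $g$ steps, using only links and edges of $H_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
There are $4\Phi|\Gamma|/Q\le B|\Gamma|$ shared edges. If the formula is satisfiable, take all of them, together with the $B$ paid edges of Lemma~\ref{lem:base} in every copy. This subgraph has at most $2B|\Gamma|\le M/\beta$ edges. It joins every pair by a path with at most $\ell=4(2qh+1)$ edges.

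Suppose the formula is unsatisfiable and the event of Lemma~\ref{lem:random} holds. Let $|H|\le M/400\le\beta B|\Gamma|/4$. At least three quarters of the copies have $|H_c|\le\beta B$. By Lemmas~\ref{lem:base} and~\ref{lem:retract}, in each such copy at least three quarters of the pairs are at distance more than $g$. These are at least $9/16$ of all pairs.
\end{proof}

\section{Hardness of Buy-at-Bulk}\label{sec:hard}

We now turn the spanner gap into a cost gap for a given function $f$. Fix $k,x,\beta$, and write $\psi=\psi_f(x,\beta,k)$. Take the graph of Theorem~\ref{thm:gap} with $g=\lceil\log_\beta k\rceil$, and repeat each pair $\mu=x/\beta$ times. This gives a buy-at-bulk instance with $k'=\mu M$ demands. If the formula is satisfiable, then~\eqref{eq:cable} with $z=x$ gives
\begin{equation}\label{eq:yes}
\OPT\le f(x)M/\beta+u(x)\ell k'=(\ell+1)\,u(x)k' .
\end{equation}
Put $\Delta=\beta^a$, $b=7a$ and $c_0=1/(400b)$.

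\begin{lemma}\label{lem:transfer}
Suppose $\psi\ge4b$, and take a routing of cost at most $c_0\psi\,u(x)k'$. Then the edges of load at least $\mu$ form a subgraph $H$ with at most $M/400$ edges, in which more than half of the pairs are at distance at most $g$.
\end{lemma}
\begin{proof}
Since $\psi u(x)\le u(\mu)$, the cost is at most $c_0u(\mu)k'=c_0f(\mu)M$. So $|H|\le c_0M$. Think of each demand as paying $u(y_e)$ on each edge $e$ of its path, where $y_e$ is the load. A demand that leaves $H$ pays at least $u(\mu)$, so at most $c_0k'$ demands do so.

Suppose that at least half of the pairs are at distance more than $g$ in $H$. Then at least $k'/3$ demands have paths with more than $g$ edges. For $1\le j\le g$ let $z_j=x\Delta^{7j}$, and call $j$ \emph{active} if $u(z_j)\ge u(x)\Delta^{-j}$.

Fix an active $j$. As $\psi\le\beta$, the number of edges of load at least $z_j$ is at most
\[
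\frac{\beta u(x)k'}{z_ju(z_j)}\le\frac{k'}{\mu\Delta^{6j}} .
\]
At most $4\Delta^{j-1}$ vertices lie within distance $j-1$ of an edge, and each is the source of at most $\Delta\mu$ demands. So at most $4k'\Delta^{-5j}\le k'/8$ demands have such an edge as their $j$-th edge. Hence at least $k'/5$ demands pay $u(z_j)$ or more on their $j$-th edge.

The inactive terms $u(z_j)$ sum to at most $u(x)$. Since $u$ is non-increasing,
\[
\sum_{j=0}^gu(x\beta^{bj})\ge\frac1b\sum_{i=0}^gu(x\beta^i)\ge\frac{\psi u(x)}b .
\]
The cost is therefore at least $\frac{k'}5u(x)(\psi/b-2)\ge\psi u(x)k'/(10b)$. This contradicts the assumed bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Suppose an algorithm has the ratio in (a) or (b). Given a formula of large size $N$, put $k=2^{(\log N)^{1-\varepsilon/2}}$ in case (a) and $k=N$ in case (b). Find $x,\beta$ with $\psi=\Psi_f(k)$. In both cases $\log\beta\le(\log N)^{1-\varepsilon/2}$. In case (a) this holds because $\beta\le k$, and in case (b) it follows from~\eqref{eq:psibound}.

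Build the instance above, using Theorem~\ref{thm:gap} with $\varepsilon/2$. Since $\beta^g\le N^2$, this takes polynomial time and $N\le k'\le N^C$, where $C$ depends only on $\varepsilon$. Choose $c=\min\{1/C,\,c_0/(\ell+1)\}$. As $\Psi_f$ is non-decreasing, the algorithm has ratio at most $c\psi$ on this instance. No ratio is below $1$, so $\psi\ge4b$.

Accept the formula if the reduction aborts, or if the edges of load at least $\mu$ in the algorithm's routing satisfy the conclusion of Lemma~\ref{lem:transfer}. By~\eqref{eq:yes} and that lemma, a satisfiable formula is always accepted. By Theorem~\ref{thm:gap}(b), an unsatisfiable one is rejected with probability at least $1/2$. So $\NP\subseteq\mathsf{coRP}$, which implies $\NP=\ZPP$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
The upper bounds follow from Theorem~\ref{thm:alg} and \S\ref{sec:examples}. Theorem~\ref{thm:hard}(a) rules out a constant factor when $\Psi_f$ is unbounded, and it gives the $\Omega(\log\log k)$ bound. Part (b) gives the $\Omega(\log^{a(1-a)}k)$ bound. When $f$ is part of the input, run the proof above with $k=N$ and the single cable from \S\ref{sec:examples}.
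\end{proof}

\section{Conclusions}

Our bounds leave a gap in the argument of $\Psi_f$. Apart from a polynomial change in $k$, it comes from the range of $\delta$ in Theorem~\ref{thm:pcp}. Can it be closed without stronger PCPs? Can the reduction be made deterministic? Finally, we have made no attempt to optimize constants, and it would be good to have a small one for power laws.

\end{document}
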